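\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\calB}{\mathcal B}
\newcommand{\calF}{\mathcal F}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calK}{\mathcal K}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\calV}{\mathcal V}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Translating solitons with positive genus and finite entropy in a slab of $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every vertical slab of width greater than $\pi$ contains properly embedded translators of mean curvature flow with any genus $g\ge0$, any number $k\ge2$ of ends, and entropy $2k$. We obtain them by joining $k$ copies of a $\Delta$-wing with small catenoidal necks, after proving that the Jacobi operator of a $\Delta$-wing has a spectral gap. The same construction gives translators of any genus with any number $k\geq3$ of paraboloidal ends.
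\end{abstract}

\section{Introduction}
A surface $M\subset\RR^3$ is a \emph{translator} if its mean curvature vector equals $e_3^\perp$, so that it moves upward with unit speed under mean curvature flow. Equivalently \cite{Il}, $M$ is minimal for the metric
\[
G=e^{z}(dx^2+dy^2+dz^2).
\]
A translator is \emph{collapsed} if it lies between two parallel vertical planes. Its \emph{entropy} is the supremum, over $X\in\RR^3$ and $T>0$, of the Gaussian areas
\[
\Theta_{X,T}(M)=\frac1{4\pi T}\int_Me^{-|\,\cdot\,-X|^2/4T}.
\]
As for minimal surfaces, a basic problem is to decide which topological types are realized by complete embedded examples.

The known examples have three main sources. The first is the study of graphs and surfaces of revolution. This gives the bowl \cite{AW}, the translating catenoids \cite{CSS}, the tilted grim reaper cylinders, and, for each $b>\pi/2$, a strictly convex graph over the strip $\RR\times(-b,b)$ called the $\Delta$-wing \cite{BLT,HIMW}. Building on \cite{Wa,SX}, Hoffman, Ilmanen, Mart\'\i n and White \cite{HIMW} showed that there are no other complete vertical graphs. The second source is limits of compact boundary value problems. In this way Hoffman, Mart\'\i n and White found the pitchforks and several periodic families \cite{HMW1}, and later the annuloids and prongs \cite{HMW2}. The third is desingularization, which Nguyen \cite{Ng} used to produce periodic translators of infinite genus.

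Mart\'\i n, Savas-Halilaj and Smoczyk \cite{MSS} raised the question of whether a complete translator can have finite nonzero genus. Examples with three paraboloidal ends were found by D\'avila, del Pino and Nguyen \cite{DPN} for large genus, and by Smith \cite{Sm} for every positive genus. These lie in no slab, and for collapsed translators the question has remained open. There is by now a substantial theory of complete embedded collapsed translators of finite genus and finite entropy, due to Gama, Mart\'\i n and M\o ller \cite{GMM1,GMM2,GMM3}, following Chini \cite{Ch}. The entropy of such a surface is an integer, and if it is less than $3$ the surface is a plane, a grim reaper cylinder or a $\Delta$-wing. If all its wings are planar it is a plane, so no examples can be made by joining vertical planes with necks. However, as far as we know, every surface in this class found so far is a disc or an annulus; see the list in \cite[\S2]{IMR}.

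If $S$ is the graph of $u$, we say that an end is \emph{asymptotic to a translate of $S$} if, outside a compact set, it is the graph of $u+v$ where $v$ has a finite limit at infinity in $S$. Our main result is the following.

\begin{thm}\label{main}
Let $b>\pi/2$, $g\ge0$ and $k\ge2$. There is a connected, properly embedded translator in the slab $\{|y|<b\}$ with genus $g$, entropy $2k$, and $k$ ends, each asymptotic to a translate of the $\Delta$-wing over $\RR\times(-b,b)$.
\end{thm}

In particular, every genus occurs with entropy $4$ in one fixed slab, so width and entropy do not bound the genus. The theorem also determines all finite topological types with ends of this kind, because for $k=1$ the maximum principle leaves only the $\Delta$-wing itself (see the end of \S5). We do not know whether positive genus can occur with entropy $3$, or with a single end of some other shape.

The proof applies equally to the bowl.

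\begin{thm}\label{bowl}
Let $g\ge0$ and $k\ge3$. There is a connected, properly embedded translator of finite entropy with genus $g$ and $k$ ends, each asymptotic to a translate of the bowl.
\end{thm}

The topological types with $k=3$ and $g\geq1$ are those of \cite{Sm}. It is remarked in \cite{DPN} that the method there extends to more ends, but that method needs large genus. Here $g$ and $k$ are independent.

The idea comes from the construction by Mart\'\i n, Mazzeo and Rodr\'\i guez \cite{MMR} of minimal surfaces of positive genus in $\mathbb H^2\times\RR$. They join disjoint vertical planes by catenoidal necks placed along common perpendiculars, and the cycles of the resulting network produce the genus. The Jacobi operator of each plane is $\Delta-1$. Because of this gap, the influence of a neck decays exponentially, and a global inverse can be patched together from the inverses on the pieces. We replace the planes by vertical translates of one convex translator. This is possible because of our third result.

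\begin{thm}\label{gap}
Let $S$ be a $\Delta$-wing or the bowl, with mean curvature $H>0$ and Jacobi operator $J=\Delta+\nabla_{\nabla z}+|A|^2$. There are constants $\sigma\in(0,1)$ and $c,C>0$ such that $\psi=(He^{\sigma z})^{-1/2}$ satisfies
\[
J(H\psi)\le-cH\psi,\qquad \psi\le Ce^{-cz}.
\]
\end{thm}

Thus necks do not make the sheets drift apart or together at infinity. For Euclidean minimal surfaces, by contrast, the logarithmic growth rates of the ends must be correctly ordered, and this restricts the known constructions severely.

Two features are absent from \cite{MMR}. Our necks must be small, and they all gather at the tip of $S$, where they interact. Necks joining the same pair of sheets attract one another. On a $\Delta$-wing, however, the $G$-distance between two nearby translates has a \emph{saddle} at the tip, which pushes necks apart in the direction across the slab. Any number of necks can then be held in equilibrium, at the zeros of a Hermite polynomial.

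Several other ideas are borrowed. Joining two $\Delta$-wings by a single small neck is suggested in \cite{HMW2}, where such annuli are obtained by a continuity method. Matching Green functions to catenoids is the basis of \cite{MPP} and of the linearized doubling of Kapouleas and McGrath \cite{Ka,KM}. The interaction terms in our balancing condition are those of Traizet \cite{Tr}, and Hermite zeros appear in a related problem in \cite{TW}. Weighted linear theories on the bowl are developed in \cite{DPN,Sm}. Our proof uses none of these gluing theorems.

The paper is organized as follows. In \S2 we study the sheets and prove Theorem~\ref{gap}. In \S3 we define balanced configurations, build approximate solutions from them, and give the examples we need. In \S4 we solve the translator equation up to two parameters for each neck. In \S5 these are removed by a flux computation, and Theorems~\ref{main} and~\ref{bowl} follow.

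\section{$\Delta$-wings and the bowl}
Throughout, $S$ is the graph of $u:\Omega\to\RR$, and is either the bowl, with $\Omega=\RR^2$, or a $\Delta$-wing, with $\Omega=\RR\times(-b,b)$ and $b>\pi/2$.

\medskip
\noindent{\bf Known properties:}
We use the following facts from \cite{AW,CSS,HIMW}; see also \cite[\S2]{HMW2}. The surface $S$ is complete, $D^2u>0$, and $u$ is even in $x$ and in $y$. We normalize $u(0)=0$ and call the origin $o$ the \emph{tip}. The height $z$ is then a proper function on $S$. For the bowl, $u$ is a function of $\rho=\sqrt{x^2+y^2}$, and $u'(\rho)/\rho\to1$ as $\rho\to\infty$. For the $\Delta$-wing, define $\vartheta\in(0,\pi/2)$ by $\cos\vartheta=\pi/(2b)$. Then, as $x'\to\pm\infty$,
\begin{equation}\label{reaper}
u(x+x',y)-u(x',0)\longrightarrow\pm x\tan\vartheta-\sec^2\vartheta\,\log\cos(y\cos\vartheta)
\end{equation}
smoothly on compact subsets of $\Omega$. The limits are tilted grim reaper cylinders. By convexity, $|u_x|\le\tan\vartheta$.

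We give $S$ the Euclidean induced metric $g_S$ and the upward unit normal $\nu$. Its second fundamental form $A$ is positive definite, with trace $H=\nu\cdot e_3$ and determinant $K$. We have
\begin{equation}\label{ident}
|\nabla z|^2=1-H^2,\quad\nabla^2z=HA,\quad\nabla H=-A\nabla z,\quad JA=0,\quad JH=0,
\end{equation}
the last two by Simons' identity. Since $|A|\le H\le1$, the surface has bounded geometry and $|\nabla\log H|\le1$. Interior estimates for $JA=0$ then give $|\nabla^mA|\le C_mH$. Hence $A/H$ and $\nabla\log H$ are bounded together with all their derivatives.

\medskip
\noindent{\bf The spectral gap:}
A vertical displacement $v$ has normal component $Hv$, so we work with
\[
Lv=H^{-1}J(Hv)=\Delta v+\langle\nabla\log\varphi^2,\nabla v\rangle,\qquad\varphi=e^{z/2}H .
\]

\begin{lem}\label{lower}
There are $\sigma_0<1$ and $c>0$ such that $H\ge ce^{-\sigma_0z}$ on $S$.
\end{lem}
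\begin{proof}
On the bowl, $H\sim(2z)^{-1/2}$. Let $S$ be a $\Delta$-wing, fix $0<m<\tan\vartheta$, and put $\sigma_0=(1+m^2)^{-1/2}$. By \eqref{reaper}, the convex set $E=\{(x,z):z\ge u(x,0)\}$ lies in a wedge $\{z\ge m|x|-C\}$. So each $(x,z)\in E$ is joined to $\del E$ by a segment of length at most $\sigma_0(z+C)$.

The half $S\cap\{y\ge0\}$ is the graph of a concave function $E\to[0,b)$ which vanishes on $\del E$. Its variation along a segment is at most $2b$. Therefore a point of $S$ at height $z$ lies within intrinsic distance $\sigma_0(z+C)+2b$ of the curve $S\cap\{y=0\}$. On that curve $H\ge\cos\vartheta$, and the lemma follows from $|\nabla\log H|\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
From \eqref{ident} and $|A|^2=H^2-2K$,
\[
e^{\sigma z}Je^{-\sigma z}=-2K-(1-\sigma)\big(\sigma-(1+\sigma)H^2\big).
\]
For any positive functions $f_1,f_2$,
\[
\frac{J\sqrt{f_1f_2}}{\sqrt{f_1f_2}}=\frac{Jf_1}{2f_1}+\frac{Jf_2}{2f_2}-\frac14\Big|\nabla\log\frac{f_1}{f_2}\Big|^2 .
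\]
Taking $f_1=H$ and $f_2=e^{-\sigma z}$ gives
\begin{equation}\label{gapformula}
-\frac{L\psi}\psi=K+\frac{1-\sigma}2\big(\sigma-(1+\sigma)H^2\big)+\frac14\Big|\sigma\nabla z-\frac{A\nabla z}H\Big|^2 .
\end{equation}
If $\frac12\le\sigma<1$, this is at least $(1-\sigma)/8$ on $\{H\le\frac13\}$.

We claim that $K+\frac14|\nabla z-A\nabla z/H|^2$ has a positive lower bound on $\{H\ge\frac13\}$. Since $K>0$, only divergent sequences in this set matter, and on the bowl there are none. On a $\Delta$-wing, let such a sequence lie over $(x_j,y_j)$. There $|Du|\le3$, so convexity gives $u(x_j,y_j)\le u(x_j,0)+3b$. Hence $|x_j|\to\infty$. Since $u$ increases with $|y|$, \eqref{reaper} shows that $y_j$ stays away from $\pm b$. We may therefore compute in the limit \eqref{reaper}. There $\mathrm{Id}-A/H$ is the orthogonal projection onto the ruling $(\cos\vartheta,0,\pm\sin\vartheta)$, so $|\nabla z-A\nabla z/H|=\sin\vartheta>0$. This proves the claim.

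The right side of \eqref{gapformula} differs from the quantity in the claim by at most $C(1-\sigma)$. So $L\psi\le-c\psi$ on all of $S$ if $\sigma$ is close enough to $1$. Taking also $\sigma>\sigma_0$, Lemma~\ref{lower} gives the decay of $\psi$.
\end{proof}

Fix this $\psi$ and a H\"older exponent $\mu\in(0,1)$. The gradient of $\log\psi$ is bounded with all its derivatives. For the Schauder and $L^q$ estimates used below, see \cite{GT}.

\begin{prop}\label{inverse}
The map $L:\psi\,C^{2,\mu}(S)\to\psi\,C^{0,\mu}(S)$ is an isomorphism. Moreover, let $D\subset S$ be a compact disc and $q>1$. If $f\in L^q$ is supported in $D$, then $Lv=f$ has a unique solution $v=L^{-1}f\in W^{2,q}_{\rm loc}$ tending to zero at infinity, and
\[
\sup|v|/\psi+\|v\|_{W^{2,q}(D)}\le C_{q,D}\|f\|_{L^q}.
\]
\end{prop}
\begin{proof}
The operator $L$ has no term of order zero, so uniqueness follows from the maximum principle. If $|f|\le\psi$, the solution of $Lv=f$ in $\{z<j\}$ with zero boundary values satisfies $|v|\le\psi/c$, by Theorem~\ref{gap}. Letting $j\to\infty$ and applying local Schauder estimates proves the first statement. For the second, solve the Dirichlet problem on a larger disc, cut the solution off outside a neighbourhood of $D$, and remove the smooth, compactly supported error using the first statement. The supremum is controlled because $W^{2,q}\subset C^0$.
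\end{proof}

\medskip
\noindent{\bf Adapted coordinates:}
Fix a smooth $\chi:\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The level sets of $t=z-u(x,y)$ are the vertical translates of $S$. The vector field
\[
\chi(x^2+y^2)\frac{Dt}{|Dt|^2}+\big(1-\chi(x^2+y^2)\big)e_3
\]
is complete on $\Omega\times\RR$, because $b>\sqrt2$. We use its flow to identify $\Omega\times\RR$ with $S\times\RR$. The second coordinate is $t$, and the field becomes $\del_t$. It is normal to the level sets near the tip, and it is vertical outside a compact subset of $S$.

Write $\calH$ for scalar mean curvature with respect to $G$. For a function $v$ on $S$, orient the graph $\{t=v\}$ by increasing $t$, and set
\[
\calN(v)=e^{z/2}H^{-1}\,\calH(\{t=v\}),
\]
with the first two factors evaluated on $S$. Since $\del_t\cdot\nu=H$, the linearization of $\calN$ at $0$ is $L$. We claim that
\begin{equation}\label{structure}
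\calN(v)=Lv+a^{ij}(p,v,\nabla v)\nabla_{ij}v+b^i(p,v,\nabla v)\nabla_iv,
\end{equation}
where $a^{ij}$ and $b^i$ vanish at $(v,\nabla v)=0$ and, for small $(v,\nabla v)$, have all derivatives bounded uniformly in $p\in S$.

The form of \eqref{structure} holds because $\calN$ is quasilinear and vanishes on constants. Uniformity needs checking only where $\del_t=e_3$. There the graph has Euclidean metric $\tilde g=g_S+2\,dz\,dv+dv^2$ and normal vector $\tilde N=(1+\langle\nabla z,\nabla v\rangle)\nu-H\nabla v$, with $\tilde N\cdot e_3=H$. Hence
\[
\calN(v)=\frac{e^{-v/2}}{|\tilde N|}\Big(\tilde g^{ij}\Big(\nabla_{ij}v+(1+\langle\nabla z,\nabla v\rangle)\frac{A_{ij}}H\Big)-1\Big),
\]
and the claim follows from the bounds on $A/H$.

Near the tip, $\del_t$ is $G$-orthogonal to the level sets and has $G$-length $\varphi$ along $S$. The level sets are $G$-minimal, so their area form does not depend on $t$. Consequently, for $p\in S$ near $o$ there are coordinates $\xi=(\xi^1,\xi^2)$ on a fixed neighbourhood of $o$, centered at $p$, in which
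\begin{equation}\label{chart}
\begin{gathered}
\hat G:=\varphi(p)^{-2}G=\hat\varphi(\xi,t)^2dt^2+h_{ab}(\xi,t)\,d\xi^ad\xi^b,\\
\hat\varphi(\xi,0)=\varphi(\xi)/\varphi(p),\qquad h(\xi,0)=\mathrm{Id}+O(|\xi|^2),\qquad\det h\equiv1 .
\end{gathered}
\end{equation}
To obtain them, take normal coordinates of $\hat G|_S$ at $p$ for the frame produced from $\del_x,\del_y$ by Gram--Schmidt, and replace $\xi^1$ by $\int_0^{\xi^1}\sqrt{\det h}$. These charts depend smoothly on $p$ and are equivariant under $y\mapsto-y$. For $p=o$, they agree with $(x,y)$ to first order. We write $\xi=(r\cos\theta,r\sin\theta)$.

\medskip
\noindent{\bf Green functions:}
In the chart at $p$ we have $L=H(p)^{-2}\Delta_\xi+O(r)\del^2+O(1)\del$. Let $\eta$ be a fixed cutoff function, even in $y$, supported in the domain of the charts and equal to $1$ near $o$. The function $f_p=L(\eta\log r)$, computed away from $p$, is $O(1/r)$ and so is bounded in $L^{4/3}$. Define $\Gamma_p=\eta\log r-L^{-1}f_p$. Then $L\Gamma_p=0$ on $S\setminus\{p\}$ and $\Gamma_p=O(\psi)$ at infinity. Since $W^{2,4/3}\subset C^{0,1/2}$,
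\begin{equation}\label{green}
\Gamma_p=\log r+c(p)+O(r^{1/2})
\end{equation}
near $p$, with $c(p)$ continuous in $p$. By scaled Schauder estimates, the remainder obeys the same bound after applying $r\del_r$ and $\del_\theta$ any number of times.

\medskip
\noindent{\bf The distance between nearby translates:}
To first order in $\varepsilon$, the $G$-distance from a point of $S$ to $S+\varepsilon e_3$ is $\varepsilon\varphi$. We need its behaviour at the tip.

\begin{prop}\label{potential}
Near the tip, $\log\varphi^2=U(x,y)+O(\rho^{n+2})$, where
\begin{itemize}
\item[i)] for a $\Delta$-wing, $n=2$ and $U=\alpha_1x^2-\alpha_2y^2$ with $\alpha_1,\alpha_2>0$;
\item[ii)] for the bowl, $n=4$ and $U=\rho^4/128$.
\end{itemize}
\end{prop}
\begin{proof}
We have $\log\varphi^2=u-\log(1+|Du|^2)$. The bowl function, which we call $u_0$ in this proof, solves $u_0''/(1+u_0'^2)+u_0'/\rho=1$. So $u_0=\rho^2/4+\rho^4/128+O(\rho^6)$, which gives ii). The equation also gives $0\le u_0'\le\rho$.

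For a $\Delta$-wing, $u=\frac12(\kappa_1x^2+\kappa_2y^2)+O(\rho^4)$ with $\kappa_1+\kappa_2=1$. Thus $U=\frac12(\kappa_2-\kappa_1)(\kappa_1x^2-\kappa_2y^2)$, and we must show that $\kappa_1<\frac12$. We use a nodal comparison, in the spirit of \cite{HIMW}. The function $f=u-u_0$ is analytic and not identically zero. It solves a linear elliptic equation with no term of order zero, whose principal part at the origin is the Laplacian. By symmetry, its leading Taylor term is $c\re(x+iy)^{2d}$ with $c\ne0$ and $d\ge1$. So $\{f>0\}$ has $2d$ sectors at the origin. They lie in different components of $\{f>0\}$: otherwise a Jordan curve on which $f\ge0$ would enclose points where $f<0$.

By the maximum principle, no component of $\{f>0\}$ has compact closure in $\Omega$. We have $f\to+\infty$ at the two edges $y=\pm b$, and $f(x,0)\to-\infty$ as $|x|\to\infty$. Suppose that $|x|$ is large and $f(x,y_0)>0$ with $y_0>0$. Then $u(x,y_0)-u(x,0)>-f(x,0)$. By convexity, for $y\ge y_0$,
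\[
u_y(x,y)\ge-f(x,0)/b>b>\del_yu_0(x,y).
\]
So $f$ stays positive on the segment from $(x,y_0)$ to the edge. It follows that every component of $\{f>0\}$ contains a neighbourhood of one of the edges.

Hence $d=1$, and there are exactly two components, exchanged by $y\mapsto-y$. They cannot meet the $x$-axis, so $c<0$. This says that $\kappa_1<\frac12$.
\end{proof}

\section{Families of nearly translating surfaces}
We now take $k$ nearby translates of $S$ and join consecutive ones by small catenoids near the tip. The positions of the catenoids are recorded by a finite set of points in the plane.

\subsubsection*{Balanced configurations}
A \emph{configuration with $k$ sheets} consists of:
\begin{itemize}
\item[i)] a finite set $I$ and a surjective \emph{level} function $\ell:I\to\{1,\dots,k-1\}$;
\item[ii)] positive weights $a_1,\dots,a_{k-1}$; we write $a(i)=a_{\ell(i)}$;
\item[iii)] distinct points $\zeta_i\in\RR^2=\mathbb C$, $i\in I$, such that the set of points of each level is invariant under complex conjugation.
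\end{itemize}
Conjugation induces an involution $i\mapsto i'$ of $I$. Let $\calV=\{\zeta\in\mathbb C^I:\zeta_{i'}=\overline{\zeta_i}\}$. With $U$ as in Proposition~\ref{potential}, define the \emph{forces}
\begin{equation}\label{force}
F_i(\zeta)=a(i)\nabla U(\zeta_i)+\sum_{l\ne i}c_{il}\,a(l)\frac{\zeta_i-\zeta_l}{|\zeta_i-\zeta_l|^2},
\end{equation}
where $c_{il}=2$ if $\ell(i)=\ell(l)$, $c_{il}=-1$ if $|\ell(i)-\ell(l)|=1$, and $c_{il}=0$ otherwise. Then $F$ maps an open subset of $\calV$ into $\calV$. The configuration is \emph{balanced} if $F(\zeta)=0$, and \emph{nondegenerate} if $DF(\zeta):\calV\to\calV$ is invertible. As in \cite{MMR}, the reflection symmetry serves to remove a degeneracy caused by an isometry, here the rotation of the bowl.

\subsubsection*{From configurations to nearly translating surfaces}
Fix a configuration $\zeta^0$, and let $\zeta$ vary in a small closed ball $\calK\subset\calV$ around it. For small $\tau>0$, put
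\[
\Lambda=\log(1/\tau),\quad\delta=\Lambda^{-1/n},\quad\rho_1=\tau^{3/4},\quad\rho_2=\tau^{1/2},\quad\rho_3=\tau^{1/4}.
\]
Let $p_i\in S$ be the point over $\delta\zeta_i$. Near $p_i$ we always use the chart \eqref{chart} centered there, with radial function $r=r_i$, and we write $\chi_m=\chi(r/\rho_m)$. Let $D_i=\{r_i\le\varepsilon_0\delta\}$, where $\varepsilon_0$ is fixed so that $10\varepsilon_0<|\zeta_i-\zeta_l|$ for $i\neq l$ and $\zeta\in\calK$. Neck $i$ will join the sheets numbered $i^-=\ell(i)$ and $i^+=\ell(i)+1$. Let $I_j$ be the set of necks attached to sheet $j$.

All estimates below are uniform in $\zeta\in\calK$. We write $X\lesssim Y$ if $X\le C_\varepsilon\tau^{-\varepsilon}Y$ for every $\varepsilon>0$, and $\calO(Y)$ for a quantity of size $\lesssim Y$. In particular, powers of $\Lambda$ are $\calO(1)$. The symbol $O(\cdot)$ keeps its usual meaning. For functions, both symbols include the corresponding bounds on scale-invariant derivatives, to the order needed.

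For real numbers $\beta=(\beta_i^\pm)_{i\in I}$, set
\[
\Gamma_j[\beta]=\sum_{i^+=j}\beta_i^+\Gamma_{p_i}+\sum_{i^-=j}\beta_i^-\Gamma_{p_i}.
\]
The distances between the $p_i$ are comparable to $\delta$. So by \eqref{green} there is a linear map $\calB$ such that, on $D_i$,
\begin{equation}\label{regular}
\Gamma_{i^\pm}[\beta]=\beta_i^\pm\log r+(\calB\beta)_i^\pm+O\big(|\beta|(r^{1/2}+r/\delta)\big),\qquad\|\calB\|\le C\log\Lambda .
\end{equation}
Outside the discs $D_i$, $i\in I_j$, we have $|\Gamma_j[\beta]|\le C|\beta|\psi\log\Lambda$.

Define $c_1=0$ and $c_{j+1}=c_j+2a_j\tau\Lambda$. Sheet $j$ will be modelled on the graph of
\[
V_j=c_j+\Gamma_j[\beta],\qquad\beta_i^\pm=\pm\tau_i,
\]
and neck $i$ on the catenoid $r=\tau_i\cosh s$, $t=t_i+\tau_is$. The two halves of this catenoid are the graphs of
\[
t_i\pm\tau_i\arccosh(r/\tau_i)=t_i\pm\tau_i\log(2r/\tau_i)+O(\tau^3/r^2).
\]
We choose $\tau_i$ and $t_i$ so that the constant terms match:
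\begin{equation}\label{match}
t_i\pm\tau_i\log(2/\tau_i)=c_{i^\pm}+(\calB\beta)_i^\pm .
\end{equation}
Write $\tau_i=\tau m_i$. The difference of the two equations \eqref{match} is
\[
m_i=a(i)+\frac1\Lambda\Big(m_i\log\frac{m_i}2+\frac{(\calB\beta)_i^+-(\calB\beta)_i^-}{2\tau}\Big).
\]
Near $m_i=a(i)$ the last term is $O(\Lambda^{-1}\log\Lambda)$ in $C^1$. So there is a unique nearby solution, continuous in $\zeta$, and $\tau_i=(a(i)+o(1))\tau$. The sum of the two equations then determines $t_i=O(\tau\Lambda)$.

Define $\Sigma=\Sigma(\tau,\zeta)$ as the union of the catenoid pieces $\{r\le\rho_1\}$ and $k$ \emph{sheets}. Sheet $j$ is a graph over $S\setminus\bigcup_{i\in I_j}\{r_i<\rho_1\}$. Its graph function is $V_j$, except that near $p_i$, for $j=i^\pm$, we use
\[
\chi_1\cdot\big(t_i\pm\tau_i\arccosh(r/\tau_i)\big)+(1-\chi_1)V_j .
\]
The surface $\Sigma$ is connected, has $k$ ends, and has Euler characteristic $k-2|I|$. So its genus is $|I|-k+1$.

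By \emph{neck $i$} we mean the $i$th catenoid piece together with the parts of sheets $i^\pm$ over $D_i$. We parametrize it by $(s,\theta)$, where $r=\tau_i\cosh s$ and $s>0$ on the upper half. By \eqref{regular} and \eqref{match}, on neck $i$
\begin{equation}\label{neck}
t=t_i+\tau_is+O(\tau r^{1/2}+\tau r/\delta).
\end{equation}

We deform $\Sigma$ along a transverse field $\mathbf n$. Let $N_0=(-\sech s\cos\theta,-\sech s\sin\theta,\tanh s)$ be the Euclidean unit normal of the catenoid in the coordinates $(\xi,t)$. On neck $i$ put
\[
\mathbf n=(-1)^{i^+}\big(\chi_1N_0+(1-\chi_1)\operatorname{sgn}(s)\,\del_t\big),
\]
and on the rest of sheet $j$ put $\mathbf n=(-1)^j\del_t$. For a function $w$ on $\Sigma$, let $\Sigma(w)$ be the surface obtained by adding $w\mathbf n$ in these coordinates. We orient it by $\mathbf n$.

Next we define a local length scale $R$. On sheet $j$ let
\[
R_j=\Big(1+\eta\sum_{i\in I_j}(H(p_i)r_i)^{-2}\Big)^{-1/2}.
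\]
Put $R=\chi_1H(p_i)r+(1-\chi_1)R_j$ on the necks and $R=R_j$ elsewhere. Let $\hat g$ be $R^{-2}$ times the Euclidean induced metric of $\Sigma$. It has uniformly bounded geometry, and it is uniformly equivalent to $ds^2+d\theta^2$ on the necks and to $R^{-2}g_S$ on the sheets. For $m=0,2$, set
\[
\|w\|_m=\sup_{p\in\Sigma}\psi(p)^{-1}\|w\|_{C^{m,\mu}(B_1(p),\hat g)} .
\]
Here and below, functions on $S$ are pulled back to $\Sigma$ by the projection $S\times\RR\to S$. Finally, write
\[
\calM(w):=R^2e^{z/2}H^{-1}\,\calH(\Sigma(w))=\calM(0)+Pw+Q(w),
\]
where $P$ is the linearization at $w=0$. The surface $\Sigma(w)$ is a translator exactly when $\calM(w)=0$. The model for $P$ on a neck is
\[
P_0=\del_s^2+\del_\theta^2+2\sech^2s,
\]
which is $r^2$ times the Jacobi operator of the Euclidean catenoid.

\begin{prop}\label{estimates}
For small $\tau$ the following hold.
\begin{itemize}
\item[i)] $\|\calM(0)\|_0\lesssim\tau^{5/4}$.
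\item[ii)] Up to operators whose coefficients with respect to $\hat g$ are $\calO(\tau^{1/4})$, we have $P=R^2L$ on the sheets, and $P=P_0$ on the part $\{r\le2\rho_3\}$ of each neck. On $\{\rho_1\le r\le2\rho_3\}$, all three operators agree in this sense with $\Delta_0=(r\del_r)^2+\del_\theta^2$.
\item[iii)] If $\|w\|_2,\|w'\|_2\le c\tau$, then
$\|Q(w)-Q(w')\|_0\le C\tau^{-1}(\|w\|_2+\|w'\|_2)\|w-w'\|_2$.
\end{itemize}
\end{prop}
\begin{proof}
Let $v$ be the graph function of sheet $j$. There $\calM(w)=(-1)^jR^2\calN(v+(-1)^jw)$. We have $\|v-c_j\|_2\lesssim\tau$ and $R\ge c\rho_1$, so $|v|+|\nabla v|\lesssim\tau^{1/4}$. Now \eqref{structure} gives ii) and iii) on the sheets. It also gives i) outside the regions $\{r\le2\rho_1\}$, since there $Lv=LV_j=0$.

Next consider a unit $\hat g$-ball on neck $i$, centered at a point with $r=r_0\le2\rho_3$. On this ball $R^2e^{z/2}H^{-1}=\varphi(p_i)r^2(1+\calO(r))$. So $\calM(w)$ is $r^2(1+\calO(r))$ times the mean curvature with respect to $\hat G$. Translate the center to the origin and dilate the coordinates $(\xi,t)$ by $1/r_0$. After this dilation:
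\begin{itemize}
\item $r_0^{-2}\hat G$ differs from the Euclidean metric by $\calO(r_0)$, because $|t|\lesssim\tau\le Cr_0$;
\item $\Sigma$ is a piece of catenoid with bounded geometry, displaced where $r\ge\rho_1$ by $\calO(\tau r_0^{-1/2})$, by \eqref{neck};
\item $\mathbf n$ differs from $\pm N_0$ by $O(\tau/\rho_1)=O(\tau^{1/4})$.
\end{itemize}
Thus $\calM(w)=r_0\Phi(w/r_0)$, where $\Phi$ is a second order quasilinear operator with uniformly smooth coefficients. Its linearization at $0$ is within $\calO(\tau^{1/4})$ of $P_0$. This proves ii) and iii) on these balls. It also gives $\calM(0)=\calO(r_0^2+\tau r_0^{1/2})$, which is $\calO(\tau^{11/8})$ when $r_0\le C\rho_1$. This completes i). The last assertion of ii) holds because $\sech s=O(\tau^{1/4})$ for $r\ge\rho_1$.
\end{proof}

\subsubsection*{Examples}

\begin{prop}\label{examples}
Let $g\ge0$. Let $k\ge2$ if $S$ is a $\Delta$-wing, and $k\ge3$ if $S$ is the bowl. Then there is a balanced nondegenerate configuration with $k$ sheets and $|I|=g+k-1$.
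\end{prop}
\begin{proof}
Put $m=g+1$. We first treat the smallest value of $k$, and then add levels one at a time.

\smallskip
\emph{The $\Delta$-wing, $k=2$.} Take $m$ points of level $1$, with $a_1=1$. Then $F$ is the gradient of
\[
\sum_iU(\zeta_i)+2\sum_{i<l}\log|\zeta_i-\zeta_l| .
\]
Restrict this function to points $\zeta_i=(0,y_i)$ with $y_1<\dots<y_m$. Since $U(0,y)=-\alpha_2y^2$, the restriction attains a maximum. By the symmetry $x\mapsto-x$, the maximum point is balanced. (The numbers $\sqrt{\alpha_2}\,y_i$ are the zeros of the $m$th Hermite polynomial.) The full Hessian there is
\[
2\alpha_1\sum\dot x_i^2-2\alpha_2\sum\dot y_i^2+2\sum_{i<l}\frac{(\dot x_i-\dot x_l)^2-(\dot y_i-\dot y_l)^2}{(y_i-y_l)^2}.
\]
This is a positive definite form in $\dot x$ plus a negative definite form in $\dot y$. So $DF$ is invertible on $\mathbb C^m$, and hence on the invariant subspace $\calV$.

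\smallskip
\emph{The bowl, $k=3$.} If $m=1$, take one real point in each level, with $a_1=a_2=1$. On $\calV$, the map $F$ is the gradient of $(x_1^4+x_2^4)/128-\log(x_2-x_1)$. This function has a minimum with $x_2=-x_1>0$, and its Hessian there is positive definite.

If $m\ge2$, let $\omega=e^{2\pi i/m}$. Take $\zeta_j=\omega^j$, $1\le j\le m$, in level $1$ with $a_1=1$, and take $\zeta_0=0$ in level $2$ with $a_2=m-1+\frac1{32}$. For $1\leq j\leq m$, and with all sums taken over level $1$,
\[
\zeta_j\overline{F_j}=\frac{|\zeta_j|^4}{32}+2\sum_{l\ne j}\frac{\zeta_j}{\zeta_j-\zeta_l}-\frac{a_2\zeta_j}{\zeta_j-\zeta_0},\qquad
\overline{F_0}=\frac{a_2|\zeta_0|^2\overline{\zeta_0}}{32}-\sum_l\frac1{\zeta_0-\zeta_l}.
\]
These vanish, because $\sum_{l=1}^{m-1}(1-\omega^l)^{-1}=(m-1)/2$.

Write an element of the kernel of $DF$ in $\calV$ as $\dot\zeta_j=\omega^je_j$ and $\dot\zeta_0=q$. Then $q$ and $e_m$ are real, and
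\begin{equation}\label{ring}
\tfrac18\re e_j+(Be)_j=a_2q\,\omega^{-j},\qquad\sum_je_j\omega^{-j}=q\sum_j\omega^{-2j},
\end{equation}
where $(Be)_j=2\sum_{l\ne j}(e_j-e_l)/|\omega^j-\omega^l|^2$. The real symmetric matrix $B$ is nonnegative, its kernel consists of the constants, and it has eigenvalue $m-1$ on the vectors $(\omega^{\pm j})$. The first equation therefore gives
\[
e_j=a_2q\Big(\frac{\cos(2\pi j/m)}{m-1+\frac18}-i\,\frac{\sin(2\pi j/m)}{m-1}\Big).
\]
For $m\ge3$, the second equation in \eqref{ring} becomes $q\big((m-\frac78)^{-1}-(m-1)^{-1}\big)=0$. For $m=2$, it becomes $\frac{11}{12}q=q$. In both cases $q=0$, and then $e=0$.

\smallskip
\emph{Adding a level.} Start with a balanced nondegenerate configuration with $k$ sheets. Add one point $\zeta_*=x_*/\varepsilon$ on the positive real axis, with level $k$ and weight $\varepsilon^n$. In both cases of Proposition~\ref{potential}, $U(x,0)=\alpha x^n$ with $\alpha>0$. The new force is real, and
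\[
\varepsilon^{-1}F_*=n\alpha x_*^{n-1}-a_{k-1}\sum_{\ell(l)=k-1}\re\frac1{x_*-\varepsilon\zeta_l}.
\]
The old forces of level $k-1$ change by $\varepsilon^{n+1}/(x_*-\varepsilon\overline{\zeta_l})$, and the others do not change. These expressions are smooth up to $\varepsilon=0$. At $\varepsilon=0$ the system splits into the old one and an equation $n\alpha x_*^{n-1}=C/x_*$ with $C>0$, which has a simple positive root. The implicit function theorem gives a balanced nondegenerate configuration for small $\varepsilon>0$. Both $k$ and $|I|$ have increased by one.
\end{proof}

\section{Perturbation of $\Sigma$}
The operator $P_0$ has the decaying Jacobi fields $\sech s\cos\theta$ and $\sech s\sin\theta$, which come from horizontal translations. We therefore invert $P$ only modulo the components of
\[
Z=\chi(|s|)\sech s\,(\cos\theta,\sin\theta).
\]
We write $Z_i$ for this function on neck $i$, extended by zero. We begin with the model problem, on the cylinder $\RR\times\mathbb S^1$ with $r=\tau_i\cosh s$.

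\begin{lem}\label{catenoid}
Let $f\in C^{0,\mu}(\RR\times\mathbb S^1)$ be supported in $\{r\le2\rho_2\}$, and let $\gamma^\pm\in\RR$. There are a function $w$, a vector $\lambda\in\RR^2$ and numbers $\beta^\pm$, all linear in $(f,\gamma)$, such that $P_0w=f+\lambda\cdot Z$. If $\|f\|_{C^{0,\mu}}+|\gamma|\le1$, then:
\begin{itemize}
\item[i)] $|\lambda|+|\beta|+\|w\|_{C^{2,\mu}(\{r\le2\rho_3\})}\lesssim1$;
\item[ii)] $w=\beta^\pm\log r+\gamma^\pm+\calO(\tau^{1/4})$ in $C^{2,\mu}$ on $\{\rho_3\le r\le2\rho_3,\ \pm s>0\}$.
\end{itemize}
If $f=0$, then $|\beta|\le C|\gamma|/\Lambda$.
\end{lem}
\begin{proof}
Write $\{r\le2\rho_2\}=\{|s|\le s_2\}$. Then $s_2\le C\Lambda$, so $\|f\|_{L^2}\lesssim1$. We split $f$ into three parts according to its frequency in $\theta$.

On frequencies of absolute value at least $2$, the operator $-P_0$ is coercive, so there is a unique solution $w\in H^1$. Let $\phi(s)$ be bounded with $|\phi'|\le1$. Testing the equation with $e^{2\phi}w$ gives
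\[
-\int e^{2\phi}fw=\int|\nabla(e^\phi w)|^2-(\phi'^2+2\sech^2s)(e^\phi w)^2\ge\int(e^\phi w)^2 .
\]
Let $\phi$ increase to $(|s|-s_2)_+$. Local estimates then give $w=\calO(\min(1,\rho_2/r))$.

On frequencies $\pm1$ the operator is $\del_s^2-1+2\sech^2s$. It is self-adjoint and Fredholm on $L^2(\RR)$, with kernel spanned by $\sech s$. Choose $\lambda$ so that $f+\lambda\cdot Z$ is orthogonal to the kernel, and take the solution orthogonal to the kernel. Its $L^2$ norm is $\lesssim1$, and its Fourier coefficients are multiples of $\sech s$ on each half-line $\pm s\ge s_2$. So again $w=\calO(\min(1,\rho_2/r))$. Note that $\rho_2/\rho_3=\tau^{1/4}$.

On frequency $0$, the homogeneous solutions are $\tanh s$ and $s\tanh s-1$. On the two annuli in ii) they equal, up to $\calO(\tau^{3/2})$,
\[
\pm1\qquad\text{and}\qquad\log r+\log(2/\tau_i)-1 .
\]
Solve the inhomogeneous equation with zero Cauchy data at $s=0$. By variation of parameters, this solution is $\calO(1)$ for $r\le2\rho_3$. On each half-line $\pm s\ge s_2$ it is a combination of the two homogeneous solutions with coefficients $\calO(1)$. Now add the unique homogeneous solution which makes the two constant terms equal to $\gamma^\pm$. This proves i) and ii). If $f=0$, we obtain $\beta^\pm=\frac12(\gamma^++\gamma^-)/(\log(2/\tau_i)-1)$.
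\end{proof}

We now patch this inverse with the inverse of $L$ on the sheets.

\begin{prop}\label{rightinverse}
For small $\tau$ there are linear maps $f\mapsto\calG f$ and $f\mapsto\lambda_i(f)\in\RR^2$ such that
\[
P\calG f=f+\sum_i\lambda_i(f)\cdot Z_i,\qquad\|\calG f\|_2+\sum_i|\lambda_i(f)|\lesssim\|f\|_0 .
\]
\end{prop}
\begin{proof}
Let $\|f\|_0\le1$. On neck $i$ put $f_i=\chi_2f$. On sheet $j$ let $f^j=f-\sum_{i\in I_j}f_i$, extended by zero to all of $S$, and set $W_j^0=L^{-1}(R^{-2}f^j)$.

The function $f^j$ vanishes where $r_i\le\rho_2$, $i\in I_j$. So the $L^q$ norm of $R^{-2}f^j$ on a fixed disc around $o$ is at most $C_q\tau^{1/q-1}$. Apply the two parts of Proposition~\ref{inverse} to $\eta R^{-2}f^j$ and $(1-\eta)R^{-2}f^j$, with $q$ arbitrarily close to $1$. This gives $|W_j^0|\lesssim\psi$, and scaled Schauder estimates give $\|W_j^0\|_2\lesssim1$ on the sheet. Since $LW^0_j=0$ on $\{r_i<\rho_2\}$, interior estimates also give
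\begin{equation}\label{flat}
W_j^0=W_j^0(p_i)+\calO(\rho_1/\rho_2)=W_j^0(p_i)+\calO(\tau^{1/4})\quad\text{on }\{r_i\le2\rho_1\}.
\end{equation}

For given numbers $\gamma=(\gamma_i^\pm)$, let $w_i,\lambda_i,\beta_i^\pm$ be produced from $(f_i,\gamma_i^\pm)$ by Lemma~\ref{catenoid}. We require that
\[
\gamma_i^\pm=W^0_{i^\pm}(p_i)+(\calB\beta)_i^\pm .
\]
The right side is an affine function of $\gamma$. Its linear part has norm at most $C\Lambda^{-1}\log\Lambda$, and its constant part is $\calO(1)$. So there is a unique solution. It is linear in $f$, and $|\gamma|+|\beta|\lesssim1$.

Put $W_j=W_j^0+\Gamma_j[\beta]$. On the half of neck $i$ belonging to sheet $j=i^\pm$, put $l=\beta_i^\pm\log r+\gamma_i^\pm$. By \eqref{regular}, \eqref{flat} and Lemma~\ref{catenoid},
\begin{equation}\label{overlap}
W_j-l=\calO(\tau^{1/4})\ \text{ on }\operatorname{supp}\nabla\chi_1,\qquad w_i-l=\calO(\tau^{1/4})\ \text{ on }\operatorname{supp}\nabla\chi_3 .
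\end{equation}
Define $\tilde\calG f$ to be $w_i$ where $r\le\rho_1$, to be
\[
l+(1-\chi_1)(W_j-l)+\chi_3(w_i-l)
\]
on the annuli $\{\rho_1\le r\le2\rho_3\}$, and to be $W_j$ on the rest of sheet $j$. These definitions fit together, and $\|\tilde\calG f\|_2\lesssim1$.

We claim that
\[
\Big\|P\tilde\calG f-f-\sum\lambda_i\cdot Z_i\Big\|_0\lesssim\tau^{1/4}.
\]
Away from the annuli this follows from Proposition~\ref{estimates} ii), since $P_0w_i=f_i+\lambda_i\cdot Z_i$ and $R^2LW_j=f^j$. On the annuli we may replace each operator by $\Delta_0$, which annihilates $l$. The commutators with the cutoffs are controlled by \eqref{overlap}. So there
\[
P\tilde\calG f=(1-\chi_1)(1-\chi_2)f+\chi_3\chi_2f+\calO(\tau^{1/4})=f+\calO(\tau^{1/4}).
\]
This proves the claim. The error operator thus has norm less than $\frac12$ for small $\tau$, and a Neumann series removes it.
\end{proof}

\begin{prop}\label{nonlinear}
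For small $\tau$ and every $\zeta\in\calK$, there are a smooth function $w$ on $\Sigma(\tau,\zeta)$ and vectors $\lambda_i\in\RR^2$ such that
\[
\calM(w)=\sum_i\lambda_i\cdot Z_i,\qquad\|w\|_2\le\tau^{6/5}.
\]
The surface $\Sigma(w)$ is properly embedded and symmetric under $y\mapsto-y$. It depends continuously on $\zeta$ in $C^2_{\rm loc}$.
\end{prop}
\begin{proof}
Consider the map $w\mapsto-\calG(\calM(0)+Q(w))$ on the ball $\|w\|_2\le\tau^{6/5}$. By Propositions~\ref{estimates} and~\ref{rightinverse}, its values have norm $\lesssim\tau^{5/4}+\tau^{7/5}$, and its Lipschitz constant is $\lesssim\tau^{1/5}$. So it has a unique fixed point. This solves the equation, and is smooth by elliptic regularity. Every step of the construction commutes with the reflection, so $\Sigma(w)$ is symmetric.

For continuity, fix $\tau$. Identify the surfaces $\Sigma(\tau,\zeta)$ by diffeomorphisms which depend continuously on $\zeta$ and cover the identity of $S$ outside a compact set. Each ingredient of $\tilde\calG f$ is either explicit or the unique solution of a linear problem with uniform bounds. Suppose that $\zeta$ converges and that $f$ converges locally uniformly with $\|f\|_0$ bounded. By the Arzel\`a--Ascoli theorem and uniqueness, $\tilde\calG f$ then converges in $C^2_{\rm loc}$, and the $\lambda_i$ converge. The Neumann series and the fixed point iteration converge uniformly in $\zeta$, so $w$ is continuous in the same sense.

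It remains to prove embeddedness. Let $M_i\subset\Sigma(w)$ be the image of neck $i$. It lies over $D_i$, and by \eqref{neck} it is parametrized by
\begin{equation}\label{position}
(\xi,t)=(r\cos\theta,\,r\sin\theta,\,t_i+\tau_is)+O(\tau^{6/5}+\tau r^{1/2}+\tau r/\delta).
\end{equation}
The error in $\xi$ is $O(\tau^{6/5})$ and vanishes for $r\ge2\rho_1$. Fix a large $s_0$. After dilation by $1/\tau_i$, the part $|s|\le s_0+1$ converges in $C^1$ to a piece of catenoid. The two parts $\pm s\ge s_0$ are graphs over the $\xi$-plane, lying on opposite sides of $t=t_i$. Points with the same image have values of $r$ that differ by $o(\tau)$. So $M_i$ is embedded.

The rest of sheet $j$ is a graph on which $t=c_j+O(\tau\log\Lambda)$. On $M_i$, the function $t$ lies between $c_{i^-}$ and $c_{i^+}$, up to an error of the same size. The discs $D_i$ are disjoint, and $c_{j+1}-c_j=2a_j\tau\Lambda$ is much larger than $\tau\log\Lambda$. So these pieces meet only along their common boundary circles. Finally, $t$ is bounded on $\Sigma(w)$ and $z$ is proper on $S$, so the embedding is proper.
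\end{proof}

\section{Fluxes and the positions of the necks}
We now choose $\zeta$ so that all the $\lambda_i$ vanish. On $M_i$ we use the metric $\hat G$ of \eqref{chart}, with unit normal $N$, mean curvature vector $\vec\calH$ and outward conormal $\mathbf m$. Write $\del_a=\del/\del\xi^a$. Define $\calF_i\in\RR^2$ by
\begin{equation}\label{firstvar}
(\calF_i)_a=-\int_{M_i}\hat G(\vec\calH,\del_a)=\int_{M_i}\Div_{M_i}\del_a-\int_{\del M_i}\hat G(\del_a,\mathbf m),\qquad a=1,2 .
\end{equation}

\begin{prop}\label{flux}
For small $\tau$, we have $\calF_i=0$ if and only if $\lambda_i=0$. Moreover, uniformly on $\calK$ as $\tau\to0$,
\[
\calF_i=\frac{2\pi a(i)\tau^2}\delta\big(F_i(\zeta)+o(1)\big).
\]
\end{prop}
\begin{proof}
On $M_i$ we have $\vec\calH=(1+o(1))r^{-2}(\lambda_i\cdot Z)N$, which is supported in $|s|\le2$. There the area element is $(1+o(1))r^2\,ds\,d\theta$, and $N=\pm N_0+o(1)$. Hence $\calF_i=\pm(c_0\mathrm{Id}+o(1))\lambda_i$, where $c_0=\pi\int\chi(|s|)\sech^2s\,ds>0$. This proves the first statement. For the second, we compute the two terms on the right of \eqref{firstvar}.

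\smallskip
\emph{The interior term.} Let $N'$ be the component of $N$ tangent to the level sets of $t$, so that $|N'|=\hat\varphi|\nabla^{M_i}t|$. Since $\det h=1$, the tensor $\del_ah$ is trace free with respect to $h$. Therefore
\begin{align*}
\Div_{M_i}\del_a=\tfrac12\operatorname{tr}_{M_i}(\del_a\hat G)&=\tfrac12(\del_a\log\hat\varphi^2)|N'|^2-\tfrac12(\del_ah)(N',N')\\
&=\big(\tfrac12\del_a\log\varphi^2(p_i)+O(r+\tau\Lambda)\big)|N'|^2 .
\end{align*}
By \eqref{position}, the induced metric is $(1+o(1))r^2(ds^2+d\theta^2)$. By conformal invariance of the Dirichlet integrand,
\[
|N'|^2\,d\mathrm{Area}=(1+o(1))\,\tau_i^2\big(1+O(\tau^{1/5}+r^{1/2}+r/\delta)\big)\,ds\,d\theta .
\]
The range of $s$ has length $(2+o(1))\Lambda$, and $\int r\,ds=O(\delta)$. Thus
\[
\int_{M_i}\Div_{M_i}\del_a=(2\pi+o(1))\tau_i^2\Lambda\,\del_a\log\varphi^2(p_i)+O(\tau^2\delta).
\]
Proposition~\ref{potential} gives $\del_a\log\varphi^2(p_i)=\delta^{n-1}(\del_aU(\zeta_i)+o(1))$. Since $\Lambda\delta^n=1$, we obtain
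\begin{equation}\label{interior}
\int_{M_i}\Div_{M_i}\del_a=\frac{2\pi\tau^2}\delta\big(a(i)^2\del_aU(\zeta_i)+o(1)\big).
\end{equation}

\smallskip
\emph{The boundary term.} Near each boundary circle $r=\varepsilon_0\delta$, the surface $M_i$ is a graph $t=v(\xi)$ with $|Dv|=O(\tau/\delta)$. Let $\mathcal W=(1+\hat\varphi^2h^{bc}v_bv_c)^{1/2}$ be its area density, and let $\hat\xi=\xi/r$. The flux of $\del_a$ through this circle is exactly
\[
\oint\big(\mathcal W\hat\xi_a-\mathcal W^{-1}\hat\varphi^2v_ah^{bc}v_b\hat\xi_c\big),
\]
where we integrate with respect to Euclidean arclength in $\xi$. Since $\oint\hat\xi_a=0$, this equals
\begin{equation}\label{pohozaev}
\oint\big(\tfrac12|Dv|^2\hat\xi_a-v_a\del_rv\big)+o(\tau^2/\delta).
\end{equation}
If $v=\beta\log r+f$ with $f$ harmonic in the disc, the integral in \eqref{pohozaev} is $-2\pi\beta\,\del_af(0)$. Indeed, the terms quadratic in $\log r$ or in $f$ integrate to zero, and the cross term is $-\beta\,\del_af/r$.

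Use \eqref{green}, the bound $\|w\|_2\le\tau^{6/5}$, and the fact that the charts at the points $p_l$ converge to the chart at $o$. On the upper and lower circles we find
\[
Dv=D\big(\pm a(i)\tau\log r+f^\pm\big)+o(\tau/\delta).
\]
Here $f^\pm$ is a sum of terms $\pm\, a(l)\tau\log|\xi+\delta(\zeta_i-\zeta_l)|$, one for each other neck $l$ attached to sheet $i^\pm$. The sign of a term is positive if neck $l$ lies below that sheet, and negative if it lies above. Hence
\[
f^+-f^-=\tau\sum_{l\ne i}c_{il}\,a(l)\log|\xi+\delta(\zeta_i-\zeta_l)| .
\]
The total flux through $\del M_i$ is therefore
\[
-\frac{2\pi\tau^2}\delta\Big(a(i)\sum_{l\ne i}c_{il}\,a(l)\frac{(\zeta_i-\zeta_l)_a}{|\zeta_i-\zeta_l|^2}+o(1)\Big).
\]
Subtracting this from \eqref{interior} and comparing with \eqref{force} finishes the proof.
\end{proof}

\begin{thm}\label{gluing}
Let $S$ be a $\Delta$-wing or the bowl, and let $\zeta^0$ be a balanced nondegenerate configuration with $k$ sheets. For every sufficiently small $\tau$, there is $\zeta\in\calK$ for which $M=\Sigma(w)$ is a translator. It is connected and properly embedded, lies in $\Omega\times\RR$, and has genus $|I|-k+1$. It has $k$ ends, which converge exponentially in $z$ to distinct vertical translates of $S$. Its entropy is $k$ times that of $S$.
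\end{thm}
\begin{proof}
Shrink $\calK$ so that $\zeta^0$ is the only zero of $F$ in it. Then $F:\calK\to\calV$ has degree $\pm1$ at $0$. By Proposition~\ref{nonlinear}, the map
\[
\zeta\longmapsto\Big(\frac{\delta\,\calF_i}{2\pi a(i)\tau^2}\Big)_{i\in I}
\]
is continuous and takes values in $\calV$. By Proposition~\ref{flux} it converges uniformly to $F$, so it has a zero for small $\tau$. At this zero every $\lambda_i$ vanishes, and $M$ is a translator. Its topology is that of $\Sigma$. Outside a compact set, sheet $j$ is the vertical graph of $u+v_j$, where $|v_j-c_j|+|\nabla v_j|\le C\psi\le Ce^{-cz}$.

It remains to compute the entropy. Since $S$ is convex, its area in any ball of radius $\rho$ is at most $4\pi\rho^2$. So the area of $M$ in any such ball is at most $C\rho^2$. By Huisken's monotonicity formula \cite{Hu} for the translating flow, $\Theta_{X+Te_3,T_0+T}(M)$ is nondecreasing in $T\ge0$. By the area bound, its limit as $T\to\infty$ does not depend on $(X,T_0)$. The entropy of $M$ is therefore $\lim_{T\to\infty}\Theta_{Te_3,T}(M)$, and the same formula holds for $S$.

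Compact sets do not contribute to this limit. Each end of $M$ is the image of the end of $S$ under a map which moves points a bounded distance and whose Jacobian tends to $1$. So each end contributes the entropy of $S$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{bowl}]
Apply Theorem~\ref{gluing} to the configurations of Proposition~\ref{examples}. The resulting translators have genus $|I|-k+1=g$ and $k$ ends. A $\Delta$-wing has entropy $2$ and the bowl has entropy $\sqrt{2\pi/e}$; see \cite[\S1]{GMM1}.
\end{proof}

We conclude by explaining why $k=1$ is excluded. Suppose that a connected, properly embedded translator $M$ has a single end, asymptotic to a translate of $S$. Comparing a large compact part of $M$ with the planes $y=\mathrm{const}$ shows that $M\subset\Omega\times\RR$. The function $t=z-u$ has a limit at infinity on $M$, so it attains a maximum or a minimum. The level sets of $t$ are translators, and the strong maximum principle shows that $M$ is one of them.

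\begin{thebibliography}{99}

\bibitem{AW} S. Altschuler and L. F. Wu, Translating surfaces of the non-parametric mean curvature flow with prescribed contact angle, Calc. Var. PDE {\bf 2} (1994), 101--111.

\bibitem{BLT} T. Bourni, M. Langford and G. Tinaglia, On the existence of translating solutions of mean curvature flow in slab regions, Anal. PDE {\bf 13} (2020), 1051--1072.

\bibitem{Ch} F. Chini, Simply connected translating solitons contained in slabs, arXiv:1912.12426.

\bibitem{CSS} J. Clutterbuck, O. Schn\"urer and F. Schulze, Stability of translating solutions to mean curvature flow, Calc. Var. PDE {\bf 29} (2007), 281--293.

\bibitem{DPN} J. D\'avila, M. del Pino and X. H. Nguyen, Finite topology self-translating surfaces for the mean curvature flow in $\RR^3$, Adv. Math. {\bf 320} (2017), 674--729.

\bibitem{GMM1} E. S. Gama, F. Mart\'\i n and N. M. M\o ller, Finite entropy translating solitons in slabs, arXiv:2209.01640.

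\bibitem{GMM2} E. S. Gama, F. Mart\'\i n and N. M. M\o ller, Uniqueness of tangent planes and (non-)removable singularities at infinity for collapsed translators, arXiv:2509.11473.

\bibitem{GMM3} E. S. Gama, F. Mart\'\i n and N. M. M\o ller, Collapsed translating solitons with planar wings, arXiv:2610.31669.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, Elliptic partial differential equations of second order, Springer, Berlin, 2001.

\bibitem{HIMW} D. Hoffman, T. Ilmanen, F. Mart\'\i n and B. White, Graphical translators for mean curvature flow, Calc. Var. PDE {\bf 58} (2019), Paper 117.

\bibitem{HMW1} D. Hoffman, F. Mart\'\i n and B. White, Scherk-like translators for mean curvature flow, arXiv:1903.04617.

\bibitem{HMW2} D. Hoffman, F. Mart\'\i n and B. White, Translating annuli for mean curvature flow, arXiv:2308.02210.

\bibitem{Hu} G. Huisken, Asymptotic behavior for singularities of the mean curvature flow, J. Differential Geom. {\bf 31} (1990), 285--299.

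\bibitem{Il} T. Ilmanen, Elliptic regularization and partial regularity for motion by mean curvature, Mem. Amer. Math. Soc. {\bf 108} (1994), no. 520.

\bibitem{IMR} D. Impera, N. M. M\o ller and M. Rimoldi, Rigidity and non-existence results for collapsed translators, arXiv:2304.11953.

\bibitem{Ka} N. Kapouleas, Minimal surfaces in the round three-sphere by doubling the equatorial two-sphere, I, J. Differential Geom. {\bf 106} (2017), 393--449.

\bibitem{KM} N. Kapouleas and P. McGrath, Generalizing the linearized doubling approach, I: General theory and new minimal surfaces and self-shrinkers, Camb. J. Math. {\bf 11} (2023), 299--439.

\bibitem{MMR} F. Mart\'\i n, R. Mazzeo and M. M. Rodr\'\i guez, Minimal surfaces with positive genus and finite total curvature in $\mathbb H^2\times\RR$, Geom. Topol. {\bf 18} (2014), 141--177; arXiv:1208.5253.

\bibitem{MSS} F. Mart\'\i n, A. Savas-Halilaj and K. Smoczyk, On the topology of translating solitons of the mean curvature flow, arXiv:1404.6703.

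\bibitem{MPP} R. Mazzeo, F. Pacard and D. Pollack, Connected sums of constant mean curvature surfaces in Euclidean $3$-space, J. Reine Angew. Math. {\bf 536} (2001), 115--165.

\bibitem{Ng} X. H. Nguyen, Translating tridents, Comm. PDE {\bf 34} (2009), 257--280.

\bibitem{Sm} G. Smith, On complete embedded translating solitons of the mean curvature flow that are of finite genus, Anal. PDE {\bf 17} (2024), 1175--1236.

\bibitem{SX} J. Spruck and L. Xiao, Complete translating solitons to the mean curvature flow in $\RR^3$ with nonnegative mean curvature, Amer. J. Math. {\bf 142} (2020), 993--1015.

\bibitem{Tr} M. Traizet, An embedded minimal surface with no symmetries, J. Differential Geom. {\bf 60} (2002), 103--153.

\bibitem{TW} M. Traizet and M. Weber, Hermite polynomials and helicoidal minimal surfaces, Invent. Math. {\bf 161} (2005), 113--149.

\bibitem{Wa} X.-J. Wang, Convex solutions to the mean curvature flow, Ann. of Math. {\bf 173} (2011), 1185--1239.

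\end{thebibliography}
\end{document}
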